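\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{dfn}{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\prob{Prob}

\begin{document}

\begin{abstract}
Lubotzky and Meiri showed that the proper powers form an exponentially small subset of $\SL_n(\Z)$. We prove that in large rank no other word behaves in this way. If a word $w$ is not a proper power and $n$ is large, then the equation $w(x_1,\ldots,x_d)=g$ is solvable in $\SL_n(\Z)$ whenever no reduction of $g$ modulo a prime has an eigenspace of dimension greater than $\varepsilon n$. A geometric sieve for random walks shows that almost all elements satisfy this condition. In particular, every element of $\SL_n(\Z)$ is a product of two values of $w$.
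\end{abstract}

\title{Sieve methods and word maps: \\ Values of words in $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A word $w$, that is, an element of a free group of rank $d$, defines a map $\Gamma^d\to\Gamma$ for every group $\Gamma$. We denote its image by $w(\Gamma)$. In simple groups these images are large. A non-trivial word is dominant on simple algebraic groups \cite{Bo}. In a non-abelian finite simple group every element is a commutator \cite{LOST}, and every element is a product of two values of a given non-trivial word once the group is large enough \cite{LST}. In an arithmetic group, membership in $w(\Gamma)$ is a Diophantine problem and much less is known. The aim of this paper is to determine which words have a large image in $\SL_n(\Z)$ when $n$ is large. We first recall the earlier results, then state ours and outline the proof.

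We measure subsets as in \cite{LM}. A finite symmetric generating set $\Sigma$ of $\Gamma$ is \emph{admissible} if its Cayley graph is not bipartite. Let $\gamma_k$ be a product of $k$ independent uniformly chosen elements of $\Sigma$. A subset $Z$ is \emph{exponentially small} if $\prob(\gamma_k\in Z)$ decays exponentially in $k$ for every admissible $\Sigma$. The large sieve gives:

\begin{thm}[Lubotzky--Meiri \cite{LM}]\label{LM}
In a finitely generated complex linear group that is not virtually solvable, the proper powers form an exponentially small set.
\end{thm}

Thus if the word $w$ is a proper power, then $w(\SL_n(\Z))$ is exponentially small. The known results in the opposite direction concern products of several values.

\begin{thm}[Dennis--Vaserstein \cite{DV}]\label{DV}
If $n$ is large enough, then every element of $\SL_n(\Z)$ is a product of six commutators.
\end{thm}

\begin{thm}[Avni--Meiri \cite{AM}]
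For every non-trivial word $w$ and all large $n$, the width of $w$ in $\SL_n(\Z)$ is at most $87$.
\end{thm}

Over $\Z_p$ with $p$ large, two values suffice for all elements that are not central modulo $p$ \cite{AGKS}. None of these results decides whether a typical integral matrix is a \emph{single} value of $w$. One may suspect that it is not. The conjugacy class of an integral matrix involves an ideal class, which is not determined by congruences, and Theorem \ref{LM} shows that a word can be dominant and still miss almost everything. We show that proper powers are the only words for which this happens.

For $g\in\SL_n(\Z)$ define
$$\kappa(g):=\max_{p}\ \max_{\lambda\in\overline{\F}_p}\ \dim\ker(g-\lambda),$$
where $p$ runs over all primes and the kernel is taken over $\overline{\F}_p$.

\begin{thmA}
Let $w$ be a non-trivial word that is not a proper power. There are $\varepsilon>0$ and $n_0$, depending only on $w$, such that for every $n\ge n_0$:
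\begin{itemize}
\item[1.] Every $g\in\SL_n(\Z)$ with $\kappa(g)\le\varepsilon n$ belongs to $w(\SL_n(\Z))$.
\item[2.] For every admissible generating set of $\SL_n(\Z)$,
$$\liminf_{k\to\infty}\prob\big(\gamma_k\in w(\SL_n(\Z))\big)\ge 1-2^{6-\varepsilon^2n^2}.$$
\end{itemize}
\end{thmA}

Together with Theorem \ref{LM} this gives a dichotomy.

\begin{corol}\label{dichotomy}
Let $w$ be a non-trivial word and let $n$ be large in terms of $w$. Then $w(\SL_n(\Z))$ is exponentially small if and only if $w$ is a proper power. Otherwise it has lower density at least $1-2^{6-\varepsilon^2n^2}$ along every admissible random walk.
\end{corol}

For example, almost every element is a commutator, an Engel commutator $[[x,y],y]$, and a product $x^my^m$ of two $m$-th powers, although almost no element is one $m$-th power. We also obtain a statement about all elements.

\begin{corol}\label{waring}
Let $w_1$ and $w_2$ be non-trivial words that are not proper powers. For all large $n$,
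$$\SL_n(\Z)=w_1(\SL_n(\Z))\,w_2(\SL_n(\Z)).$$
\end{corol}

The proof of Theorem A has three parts. The first is to show that $\kappa(\gamma_k)$ is usually small. This is a condition at all primes at once. Expansion controls the primes up to $e^{\delta k}$ for a small $\delta>0$, but the entries of $\gamma_k$ are much larger than that. The following sieve deals with the remaining primes.

\begin{thmB}
Let $\Gamma\le\SL_n(\Z)$ be finitely generated and Zariski-dense in $\SL_n$, with an admissible generating set. Let $V$ be a closed subscheme of $\SL_n$ over $\Z$ such that $V(\C)$ has codimension at least $2$. Then
$$\lim_{P\to\infty}\limsup_{k\to\infty}\prob\big(\gamma_k \bmod p\in V(\F_p)\text{ for some prime }p>P\big)=0.$$
\end{thmB}

The other two parts are linked by a normal form. Throughout, matrices act on row vectors.

\begin{dfn}
Let $\mathbf d=(d_1,\ldots,d_N)$ be a list of positive integers with sum $n$. A matrix $g\in\SL_n(\Z)$ \emph{has shape} $\mathbf d$ if there are $v_1,\ldots,v_N\in\Z^n$ such that the vectors $v_ig^j$ with $0\le j<d_i$ form a basis of $\Z^n$, and every $v_ig^{d_i}$ lies in $\Z v_1+\cdots+\Z v_N$. The list is \emph{$D$-fine} if all its entries are at most $D$ and at least $n/D$ of them equal $1$.
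\end{dfn}

The second part is linear algebra over $\Z$. We show that if $\kappa(g)\le n/(12D^4)$ and $n$ is large, then $g$ has \emph{every} $D$-fine shape. The third and main part produces one such shape that consists of word values.

\begin{thmC}
Let $w$ be a non-trivial word that is not a proper power. There is $D\ge2$ such that for every large $n$ there is a $D$-fine list $\mathbf d$ with sum $n$ for which every $g\in\SL_n(\Z)$ of shape $\mathbf d$ is a value of $w$.
\end{thmC}

To prove Theorem C we first substitute permutation matrices into $w$. We then multiply one of them by a block $H\in\SL_N(\Z)$. This block appears in the value of $w$ once for each occurrence of the letter, and we want to keep only one copy. Each unwanted copy is cancelled by six commutators, using Theorem \ref{DV}. The new blocks have unwanted copies as well, but in a suitable finite quotient of the free group these cancel in pairs. The hypothesis on $w$ guarantees that the cancellations do not interfere with each other.

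Solving word equations by working on a Cayley or Schreier graph is an old idea. The results closest to Theorem C that we know are those of Lyndon \cite{Ly} and Dougherty--Mycielski \cite{DM}, that a word which is not a proper power is surjective on infinite symmetric groups, and of Schneider--Thom \cite{ST}, who approximate elements of large classical groups by word values in the rank metric. The bases in Section \ref{sec-proof} are modelled on the canonical forms of control theory \cite{Br}. Theorem B is an analogue for random walks of the geometric sieve of Ekedahl \cite{Ek} and Poonen \cite{Po}.

Theorem A does not assert that $w$ is surjective. It says nothing about matrices with a large eigenspace modulo some prime, or about small $n$.

\section{Random walks, expanders and large eigenspaces}

\subsection{Random walks}

Let $\Gamma$ be as in Theorem B. For a fixed prime $p$, the walk equidistributes in the image of $\Gamma$ modulo $p$, since the corresponding finite graph is connected and not bipartite. We also need the following uniform version. It follows from strong approximation and the theorem of Salehi Golsefidy and Varj\'u \cite{SGV}; see \cite[\S2]{LM}. For $\Gamma=\SL_n(\Z)$ with $n\ge3$, which is the only case used in Theorem A, property (T) suffices.

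\begin{prop}\label{tau}
There are $\delta>0$ and $p_0$ such that for every $k$, every prime $p_0<p\le e^{\delta k}$ and every $Y\subseteq\SL_n(\F_p)$,
$$\left|\prob(\gamma_k\bmod p\in Y)-\frac{|Y|}{|\SL_n(\F_p)|}\right|\le e^{-\delta k}.$$
\end{prop}

By the Lang--Weil estimates \cite{LW}, a closed subscheme of $(\SL_n)^m$ whose complex points have codimension $c$ contains a proportion $O(p^{-c})$ of the $\F_p$-points. Reducing modulo an arbitrarily large fixed prime, we get:

\begin{corol}\label{escape}
The probability that an $m$-tuple of independent copies of $\gamma_k$ lies in a given proper subvariety of $(\SL_n)^m$ defined over $\Q$ tends to $0$ as $k\to\infty$.
\end{corol}

\subsection{Large eigenspaces}

Fix $2\le m\le n$. The pairs $(g,\lambda)$ for which $g-\lambda$ has corank at least $m$ form a closed subscheme of $\SL_n\times\mathbb A^1$. It is finite over $\SL_n$, because $\lambda$ is a root of the characteristic polynomial. Its image $V_m$ is therefore closed, and $\kappa(g)\ge m$ if and only if $g\bmod p\in V_m(\F_p)$ for some $p$.

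\begin{lemma}\label{count}
The codimension of $V_m(\C)$ is at least $m^2-1$, and $|V_m(\F_p)|\le 8p^{2-m^2}|\SL_n(\F_p)|$ for every prime $p$.
\end{lemma}

\begin{proof}
The matrices of corank at least $m$ have codimension $m^2$ among all matrices. Adding scalars gives a cone of codimension at least $m^2-1$. This proves the first claim.

Let $f\ne t$ be a monic irreducible polynomial in $\F_p[t]$ of degree $e\le n/m$, and put $Y=(\F_p[t]/(f))^m$. Consider pairs $(g,\iota)$, where $g\in\GL_n(\F_p)$ and $\iota:Y\to\F_p^n$ is an injective linear map intertwining $t$ with $g$. Since $\GL_n(\F_p)$ acts transitively on injective linear maps, there are exactly $|\GL_n(\F_p)|$ such pairs. If a root of $f$ is an eigenvalue of $g$ with an eigenspace of dimension at least $m$, then $g$ occurs in at least $|\GL_m(\F_{p^e})|\ge\frac14p^{em^2}$ pairs. So there are at most $4p^{1-em^2}|\SL_n(\F_p)|$ such matrices. There are at most $p^e$ choices of $f$, and $\sum_{e\ge1}4p^{1+e-em^2}\le8p^{2-m^2}$.
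\end{proof}

\section{The Geometric Sieve}

Let $\Gamma$ and $V$ be as in Theorem B, and put $h:=n^2-1=\dim\SL_n$. The idea is to test $T$ translates of $\gamma_k$ at once. All their bad primes divide a single integer, whose logarithm is only $O(k\sqrt T)$.

\subsection{Translates of a subvariety}

\begin{lemma}\label{aux}
There is a constant $C=C(V)$ with the following property. For all $s_1,\ldots,s_T\in\Gamma$ there is an integral polynomial $Q$ in the matrix entries, of degree at most $C\sqrt T$, that vanishes on every $V(\C)s_i^{-1}$ but not on all of $\SL_n(\C)$.
\end{lemma}

\begin{proof}
The rational polynomials of degree at most $e$ restrict to a space of functions of dimension at least $c_1e^h$ on $\SL_n(\C)$, and at most $c_2e^{h-2}$ on $V(\C)$. Right translation is linear in the entries, so the second bound holds for each $V(\C)s_i^{-1}$ as well. Choose $e$ with $c_1e^2>c_2T$, solve the resulting linear equations and clear denominators.
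\end{proof}

Call $(s_1,\ldots,s_T)$ \emph{generic} if any $h$ of the $T$ sets $V(\C)s_i^{-1}$ have empty intersection.

\begin{lemma}\label{generic}
Fix $T$. A $T$-tuple of independent copies of $\gamma_k$ is generic with probability tending to $1$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The variety of tuples $(g,s_1,\ldots,s_h)$ with $gs_i\in V(\C)$ for all $i$ has dimension at most $h+h(h-2)<h^2$. So its projection to $(\SL_n)^h$ lies in a proper subvariety defined over $\Q$. Apply Corollary \ref{escape}.
\end{proof}

\subsection{Proof of Theorem B}

Let $\delta$ be as in Proposition \ref{tau}. Call $g\in\Gamma$ \emph{$k$-bad} if $g\bmod p\in V(\F_p)$ for some prime $p>e^{\delta k/2}$. Let $\beta_k$ be the probability that $\gamma_k$ is $k$-bad.

\begin{prop}\label{large}
$\beta_k\to0$ as $k\to\infty$.
\end{prop}

\begin{proof}
Fix $T$. By Lemma \ref{generic} we can choose $k_0$ such that independent copies $s_1,\ldots,s_T$ of $\gamma_{k_0}$ form a generic tuple with probability at least $1-1/T$. Take them independent of $\gamma_k$, and let $B_k$ be the number of indices $i$ for which $\gamma_ks_i$ is $k$-bad. Each $\gamma_ks_i$ is distributed as $\gamma_{k+k_0}$, and a $(k+k_0)$-bad element is $k$-bad. Hence
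$$T\beta_{k+k_0}\le\mathbb E(B_k).$$

Condition on one of the finitely many generic values of $(s_1,\ldots,s_T)$, and let $Q$ be given by Lemma \ref{aux}. By the Nullstellensatz, for all but finitely many primes $p$ the polynomial $Q$ vanishes on each $V(\F_p)s_i^{-1}$, and any $h$ of these sets have empty intersection. So for large $k$, the number $B_k$ is at most $h$ times the number of primes $p>e^{\delta k/2}$ dividing $Q(\gamma_k)$.

The entries of $\gamma_k$ are at most $e^{C_1k}$ in absolute value, where $C_1>0$ depends only on the generating set. Thus $|Q(\gamma_k)|\le e^{2C_1Ck\sqrt T}$ for large $k$. If $Q(\gamma_k)\ne0$, it follows that $B_k\le C_2\sqrt T$, where $C_2:=4hC_1C/\delta$ does not depend on $T$. By Corollary \ref{escape}, the probability that $Q(\gamma_k)=0$ tends to $0$. The non-generic tuples contribute at most $1$ to $\mathbb E(B_k)$. Therefore
$$\limsup_{k\to\infty}\beta_k\le\frac{C_2\sqrt T+1}{T}.$$
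Now let $T\to\infty$.
\end{proof}

Let $P\ge p_0$. By Proposition \ref{tau} and the Lang--Weil estimates, the probability in Theorem B is at most
$$\beta_k+\sum_{P<p\le e^{\delta k/2}}\big(O(p^{-2})+e^{-\delta k}\big)\le\beta_k+O(1/P)+e^{-\delta k/2}.$$
Theorem B follows from Proposition \ref{large}. \qed

\begin{corol}\label{density}
Let $3\le m\le n$ and $g\in\SL_n(\Z)$. For every admissible generating set of $\SL_n(\Z)$,
$$\limsup_{k\to\infty}\prob\big(\kappa(\gamma_kg)\ge m\big)\le2^{6-m^2}.$$
\end{corol}

\begin{proof}
Apply Theorem B to $V_mg^{-1}$, and use equidistribution in $\SL_n(\F_p)$ for each of the primes $p\le P$. By Lemma \ref{count} the upper limit is at most $\sum_p8p^{2-m^2}\le16\cdot2^{2-m^2}$.
\end{proof}

\section{Proof of Theorem A}\label{sec-proof}

\subsection{Chains}

A subgroup of $\Z^n$ is \emph{primitive} if it is a direct summand. A \emph{chain of length $l$} is a sequence $v,vg,\ldots,vg^{l-1}$.

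\begin{lemma}\label{chain}
Let $g\in\SL_n(\Z)$ and $1\le l\le L$. Let $W\le\Z^n$ be primitive of corank at least $(\kappa(g)+1)L+2$. Then there is a chain of length $l$ whose image in $\Z^n/W$ is a basis of a primitive subgroup.
\end{lemma}

\begin{proof}
Let $K$ be $\F_p$ or $\overline\Q$. Call $v\in K^n$ \emph{bad} if $v,\ldots,vg^{l-1}$ are linearly dependent modulo $W\otimes K$, and \emph{good} otherwise. Badness is the vanishing of certain minors, which are integral polynomials in $v$ not depending on $K$. We need $v\in\Z^n$ that is good modulo every prime.

A bad vector satisfies $vf(g)\in W\otimes K$ for a non-zero $f\in K[t]$ of degree less than $L$. The eigenspaces of $g$ over $\overline K$ have dimension at most $\kappa(g)$. For $K=\overline\Q$ this follows by reducing modulo a prime. So $\dim\ker f(g)\le\kappa(g)L$, and for each $f$ the vectors in question form a subspace of codimension at least $L+2$. Over $\F_p$ there are fewer than $p^L$ choices of $f$, so good vectors exist. Over $\overline\Q$ the polynomials form a family of dimension $L$, so the bad vectors form a subvariety $Z$ of codimension at least $2$.

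Choose $v_0\in\Z^n\setminus Z$. It is bad modulo only a finite set $\mathcal P$ of primes. The lines through $v_0$ that meet $Z$ lie in a proper subvariety. Residue classes in $\Z^n$ are Zariski-dense, so we can choose $v_1\in\Z^n$ outside this subvariety, different from $v_0$, and good modulo every $p\in\mathcal P$. On the line $v_0+j(v_1-v_0)$ the minors are integral polynomials in $j$ with no common root in $\overline\Q$. Hence they generate an ideal containing a non-zero integer $q$. Take $j\equiv1$ modulo the primes in $\mathcal P$, and $j\equiv0$ modulo the other primes dividing $q$.
\end{proof}

\subsection{Shapes}

\begin{prop}\label{shape}
Let $D\ge2$ and let $n$ be large in terms of $D$. If $g\in\SL_n(\Z)$ satisfies $\kappa(g)\le n/(12D^4)$, then $g$ has shape $\mathbf d$ for every $D$-fine list $\mathbf d$ with sum $n$.
\end{prop}

\begin{proof}
Put $\rho:=\lfloor n/(2D)\rfloor$ and $m:=\lfloor n/(2D^2)\rfloor$, so that $\rho+mD\le n/D$. Set aside $\rho$ entries of $\mathbf d$ equal to $1$. Form $m$ groups, and put $D$ further entries equal to $1$ in each. Deal the remaining entries to the groups as evenly as possible. For large $n$ each group is dealt at most $2D^2+1$ entries, so its sum is at most $L:=3D^3$.

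For large $n$ we have $\rho\ge(\kappa(g)+1)L+2$. Applying Lemma \ref{chain} $m$ times, we obtain $m$ chains, whose lengths are the sums of the groups, and which together form a basis of a primitive subgroup $W$ of corank $\rho$.

Cut each chain into consecutive \emph{pieces}. The first pieces have as lengths the entries dealt to the group. The last piece, the \emph{tail}, has length $D$. Say that the vector $vg^j$ of a piece with first vector $v$ has \emph{depth} $j$. Let $W_j$ be the span of the chain vectors of depth at most $j$. Then $W_{D-1}=W$, and $W_j\subseteq W_0+W_{j-1}g$ for $j\ge1$. If a piece is not a tail, then $g$ maps its last vector into $W_0$. It remains to deal with a complement of $W$ and with the tails.

We claim that $W$ has a complement $\Lambda$ with $\Lambda g\subseteq\Lambda+W_0$. Suppose that a complement satisfies $\Lambda g\subseteq\Lambda+W_j$ for some $j\ge1$, as every complement does for $j=D-1$. For each vector $b$ in a basis of $\Lambda$, choose $b'\in W_{j-1}$ with $(b-b')g\in\Lambda+W_0$. The vectors $b-b'$ span a complement $\Lambda'$, and $\Lambda'g\subseteq\Lambda+W_0\subseteq\Lambda'+W_{j-1}$. The claim follows by descending induction. Fix such a $\Lambda$ and a basis of it.

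Let $y$ be the first vector of a tail. Expanding in our basis of $\Z^n$ gives
$$yg^D=c_0+c_1g+\cdots+c_{D-1}g^{D-1}.$$
Here $c_0\in\Lambda+W_0$, and for $j\ge1$ the vector $c_j$ is a combination of first vectors of pieces of length greater than $j$. Define
$$y_0:=y,\qquad y_i:=y_{i-1}g-c_{D-i}\quad(1\le i\le D-1).$$
Then $y_{D-1}g=c_0$, and
$$y_i=yg^i-\sum_{j=0}^{i-1}c_{D-i+j}\,g^j\equiv yg^i\pmod{W_{i-1}}\qquad(i\ge1).$$
So replacing $yg^i$ by $y_i$ in all the tails is a unitriangular change of basis.

Regard each $y_i$, and each basis vector of $\Lambda$, as a piece of length $1$. The lengths of the pieces are now the entries of $\mathbf d$. Their first vectors span the subgroup $U$ generated by $W_0$, $\Lambda$ and the vectors $y_i$ of all the tails. By construction, $g$ maps the last vector of every piece into $U$.
\end{proof}

\subsection{Completion of the proof of Theorem A}

Let $D$ be given by Theorem C and put $\varepsilon:=1/(12D^4)$. Part 1 follows from Theorem C and Proposition \ref{shape}. Part 2 follows from part 1 and Corollary \ref{density} with $m=\lfloor\varepsilon n\rfloor+1$. Corollary \ref{dichotomy} follows from part 2 and Theorem \ref{LM}.

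For Corollary \ref{waring}, choose $\varepsilon$ that works for both words, and let $g\in\SL_n(\Z)$. If $n$ is large, then by Corollary \ref{density} each of the events $\kappa(\gamma_k)\le\varepsilon n$ and $\kappa(\gamma_kg^{-1})\le\varepsilon n$ has probability greater than $1/2$ for large $k$. So both hold for some element $\gamma$. Since $\kappa$ is invariant under inversion, $g=(g\gamma^{-1})\gamma$ is the required factorization.

Only Theorem C remains to be proved.

\section{Words and finite quotients of the free group}

\subsection{Notation}

Let $F$ be the free group containing $w$. Conjugating $w$, or inverting a generator, does not change the set of values. So we may assume that $w$ is cyclically reduced, of length $\ell$, and begins with the generator $a$. The set of values in $\SL_n(\Z)$ is invariant under conjugation by $\GL_n(\Z)$.

Let $a^{\nu_1},\ldots,a^{\nu_r}$, with $\nu_j=\pm1$, be the occurrences of $a^{\pm1}$ in $w$, from left to right. If $r=1$ then $w$ is surjective on every group and there is nothing to prove, so assume $r\ge2$. Let $q_j$ be the prefix of $w$ that ends just before the $j$-th occurrence if $\nu_j=1$, and just after it if $\nu_j=-1$. Thus $q_1=1$ and $\nu_1=1$.

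Let $u\mapsto P_u$ be a representation of $F$. If we substitute $MP_a$ for $a$, and $P_x$ for every other generator $x$, then the value of $w$ is
\begin{equation}\label{fox}
\big(P_{q_1}M^{\nu_1}P_{q_1}^{-1}\big)\cdots\big(P_{q_r}M^{\nu_r}P_{q_r}^{-1}\big)\,P_w.
\end{equation}

\subsection{Lines}

A \emph{line}, in $F$ or in a quotient of $F$, is a coset $u\langle w\rangle$. The \emph{axis} of a line in $F$ is the geodesic through its points in the Cayley tree. It spells $\cdots www\cdots$. Let $[u]$ denote the edge from $u$ to $ua$. The lines whose axes contain $[u]$ are
$$uq_1^{-1}\langle w\rangle,\ \ldots,\ uq_r^{-1}\langle w\rangle.$$
They are distinct, since a geodesic crosses an edge only once. The next lemma is the only place where the hypothesis on $w$ is used.

\begin{lemma}\label{overlap}
The axes of two distinct lines have fewer than $\ell$ edges in common.
\end{lemma}

\begin{proof}
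Suppose that the axes share a segment with $\ell$ edges. Along the first axis it spells a cyclic shift of $w$. Since $w$ is not conjugate to $w^{-1}$, the second axis runs through it in the same direction. Since $w$ is not a proper power, its $\ell$ cyclic shifts are distinct words. So the two copies of $\cdots www\cdots$ are in phase, and the lines have a common point.
\end{proof}

\begin{lemma}\label{lines}
There are integers $0<k_j<k_j'$, for $2\le j\le r$, with the following property. Put $f_j:=q_j^{-1}w^{k_j}$ and $f_j':=q_j^{-1}w^{k_j'}$, and let $\mathcal U$ be the list of the elements
$$q_j^{-1},\qquad f_jq_l^{-1},\qquad f_j'q_l^{-1}\qquad(2\le j,l\le r).$$
Then the lines $\langle w\rangle$, $u\langle w\rangle$ and $wu\langle w\rangle$, for $u\in\mathcal U$, are pairwise distinct.
\end{lemma}

\begin{proof}
Put $L_j:=q_j^{-1}\langle w\rangle$. The lines $L_1,\ldots,L_r$ are distinct, and so are $wL_1=L_1,wL_2,\ldots,wL_r$. If $L_l=wL_j$, then the axis of $L_l$ contains the edges $[1]$ and $[w]$. It therefore shares more than $\ell$ edges with the axis of $L_1$, and $l=1$. So the lines $L_1$, $L_j$ and $wL_j$, for $j\ge2$, are pairwise distinct.

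We choose the exponents one at a time. Let $\mathcal L$ be the finite set of lines obtained so far, including the translates by $w$. Fix $j\ge2$ and put $f:=q_j^{-1}w^k$ with $k$ large. The new lines are the $r-1$ lines other than $L_j$ whose axes contain $[f]$, and their translates by $w$.

By Lemma \ref{overlap}, for large $k$ the only line of $\mathcal L\cup w^{-1}\mathcal L$ whose axis contains $[f]$ is $L_j$. So no new line is in $\mathcal L$. It remains to exclude that the axis of a new line $L\ne L_j$ contains both $[f]$ and $[wf]$. The edge $[wf]$ lies on the axis of $wL_j$. The nearest point projection of that axis to the axis of $L_j$ is bounded, by Lemma \ref{overlap}. So for large $k$ the geodesic from $[f]$ to $[wf]$ follows the axis of $L_j$ for at least $\ell$ edges. This forces $L=L_j$, a contradiction.
\end{proof}

\subsection{A finite quotient}

Cyclic subgroups of $F$ are closed in the profinite topology \cite{Ha}. So there is a finite quotient $G_1$ of $F$ in which the lines of Lemma \ref{lines} remain distinct. Let $s$ be a multiple of the order of $w$ in $G_1$ that exceeds every $k_j'$. Put
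$$z:=w^s,\qquad S:=\{1\}\cup\{uw^i\mid u\in\mathcal U,\ 0\le i<12s\},\qquad m:=|S|.$$

By Magnus' theorem \cite[Ch.~5]{MKS}, the lower central series of $F$ has trivial intersection and torsion-free factors. So $w$ is central and of infinite order in some nilpotent quotient of $F$. Finitely generated nilpotent groups are residually finite. Hence $F$ has finite quotients $G_2$ in which $w$ is central and has arbitrarily large order.

Let $G$ be the image of $F$ in $G_1\times G_2$. From now on we denote elements of $F$ and their images in $G$ by the same letters. With a suitable choice of $G_2$:
\begin{itemize}
\item[(a)] The element $z$ is central in $G$, and its order is greater than $2rm^4$.
\item[(b)] The $m$ elements listed in the definition of $S$ are distinct in $G$, and $S\cap wS=\emptyset$.
\end{itemize}
Indeed, (b) holds because the lines of Lemma \ref{lines} are distinct in $G$ and the order of $w$ exceeds $12s$.

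\begin{lemma}\label{packing}
There are a subset $\Pi_0\subseteq G$ and an element $y\in G$ such that:
\begin{itemize}
\item[1.] $\Pi_0$ contains $1$ and $w$, and meets every line of $G$.
\item[2.] The sets $\pi S$, for $\pi\in\Pi_0$, are pairwise disjoint.
\item[3.] None of the elements $yq_1^{-1},\ldots,yq_r^{-1}$ belongs to $\Pi_0S$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $\{1,w\}$, which satisfies 2 by (b). We add one point from each other line $x\langle w\rangle$, of the form $xz^i$. Since $z$ is central, $xz^iS$ meets $\pi S$ only if $\pi\in xSS^{-1}z^i$. The set $xSS^{-1}\langle z\rangle$ lies in a union of at most $m^2$ lines, so it contains at most $2m^2$ of the points already chosen. Each of these rules out at most $m^2$ elements $z^i$. By (a), a permissible choice remains.

If $o$ is the order of $w$ in $G$, then $|\Pi_0S|\le2m|G|/o<|G|/r$. So the $r$ sets $\Pi_0Sq_j$ do not cover $G$, and this gives $y$.
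\end{proof}

\subsection{The shape}

Put $D:=|G|+1$. Every large $n$ can be written as $b|G|+b'$, with $b$ even and $0\le b'\le b$. Let $X$ consist of $b$ copies of $G$ and $b'$ extra points, each assigned to a different copy. Let $F$ act on $X$ on the right, by multiplication on the copies of $G$ and trivially on the extra points. Identify $\Z^n$ with $\Z^X$, with basis $(e_x)_{x\in X}$, and define $e_xP_u:=e_{xu}$. Since $b$ is even, $\det P_u=1$.

Let $\Pi\subseteq X$ be the union of the $b$ copies of $\Pi_0$, and put $N:=|\Pi|$. We index the rows and columns of $N\times N$ matrices by $\Pi$. For $A\in\SL_N(\Z)$ and $u\in G$, let $A[u]\in\SL_n(\Z)$ be given by
$$e_{\pi u}\,A[u]=\sum_{\pi'\in\Pi}A_{\pi\pi'}\,e_{\pi'u}\qquad(\pi\in\Pi),$$
with all other basis vectors fixed. Then
\begin{equation}\label{move}
P_q\,A[u]\,P_q^{-1}=A[uq^{-1}].
\end{equation}
By Lemma \ref{packing}, if $u$ and $u'$ are distinct elements of $S$, then $A[u]$ and $A'[u']$ act on disjoint sets of basis vectors. In particular they commute.

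The extra points are brought in as follows. For each extra point $*$, take the element $y$ in its copy of $G$, and let $R$ map $e_y$ to $e_*$ and $e_*$ to $-e_y$. Let $R$ fix the other basis vectors, so that $R\in\SL_n(\Z)$. Let $\sigma$ be the matrix \eqref{fox} for $M=R$. It is a signed permutation matrix of determinant $1$. By part 3 of Lemma \ref{packing},
\begin{equation}\label{sigma}
e_x\sigma=e_{xw}\qquad\text{for all }x\in\Pi S.
\end{equation}
The permutation underlying $\sigma$ is obtained from that of $P_w$ by multiplying by the transpositions $(*\ \ yq_j^{-1})$. The points $yq_1^{-1},\ldots,yq_r^{-1}$ lie on distinct lines of $G$, so the effect is to merge these $r$ lines and $*$ into one cycle. Consequently every cycle of $\sigma$ meets $\Pi$ and has length at most $D$.

Cut the cycles of $\sigma$ just after each point of $\Pi$. This divides $X$ into $N$ segments, each ending in a point of $\Pi$. Let $\mathbf d$ be the list of their lengths. In each copy of $G$, the point $w$ is a segment by itself, because it is preceded by $1\in\Pi_0$. Since $b\ge n/D$, the list $\mathbf d$ is $D$-fine.

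\begin{lemma}\label{normal}
Every $g\in\SL_n(\Z)$ of shape $\mathbf d$ is conjugate in $\GL_n(\Z)$ to $H[1]\,\sigma$ for some $H\in\SL_N(\Z)$.
\end{lemma}

\begin{proof}
Let $x_i$ be the first point of the $i$-th segment. Identify the basis vector $v_ig^j$ in the definition of shape with $e_{x_i}\sigma^j$, for $0\le j<d_i$. Then $g$ agrees with $\sigma$ on $e_x$ for $x\notin\Pi$. It maps each $e_\pi$ into the span of the $e_{x_i}$, which is the span of the $e_{\pi'}\sigma$ with $\pi'\in\Pi$. So $g\sigma^{-1}$ fixes $e_x$ for $x\notin\Pi$ and preserves the span of the $e_\pi$. Its determinant is $1$.
\end{proof}

\subsection{Completion of the proof of Theorem C}

Fix $H\in\SL_N(\Z)$. By Lemma \ref{normal} it suffices to find a value of $w$ that is conjugate to $H[1]\sigma$. Since $N\ge n/D$ is large, Theorem \ref{DV} provides matrices in $\SL_N(\Z)$ with
\begin{equation}\label{six}
H^{\nu_j}\prod_{i=0}^{5}A_{j,i}B_{j,i}A_{j,i}^{-1}B_{j,i}^{-1}=1\qquad(2\le j\le r).
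\end{equation}
Define
$$M_0:=H[1]\prod_{j=2}^{r}\prod_{i=0}^{5}A_{j,i}[f_jz^{2i}]\;B_{j,i}[f_j'z^{2i}]\;A_{j,i}^{-1}[f_jz^{2i+1}]\;B_{j,i}^{-1}[f_j'z^{2i+1}].$$
Substitute $M_0RP_a$ for $a$, and $P_x$ for every other generator $x$. All these matrices lie in $\SL_n(\Z)$. We compute the value of $w$ from \eqref{fox} and \eqref{move}.

A factor $A[u]$ of $M_0$ contributes $A^{\nu_l}[uq_l^{-1}]$ for each $1\le l\le r$. Since $z=w^s$ is central in $G$, the positions $uq_l^{-1}$ are as follows, where $2\le j,l\le r$ and $0\le i\le11$:
\begin{itemize}
\item From $u=1$: the positions $1$ and $q_l^{-1}$.
\item From $u=f_jz^i$: the positions $q_j^{-1}w^{k_j+is}$ and $f_jq_l^{-1}w^{is}$.
\item From $u=f_j'z^i$: the positions $q_j^{-1}w^{k_j'+is}$ and $f_j'q_l^{-1}w^{is}$.
\end{itemize}
As $0<k_j<k_j'<s$, these are distinct elements of $S$. So all the contributions commute with each other. They also commute with the matrices $P_{q_l}RP_{q_l}^{-1}$, which act on basis vectors outside $\Pi S$. The value of $w$ is therefore $C\sigma$, where
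$$C=H[1]\prod_{u\in\mathcal U}\ \prod_{i=0}^{12s-1}C_{u,i}[uw^i]$$
for certain $C_{u,i}\in\SL_N(\Z)$, most of which are the identity.

We claim that for every $u\in\mathcal U$,
\begin{equation}\label{cancel}
C_{u,0}C_{u,1}\cdots C_{u,12s-1}=1.
\end{equation}
For $u=q_j^{-1}$, the contributions in order of position are
$$H^{\nu_j},\ A_{j,0},\ B_{j,0},\ A_{j,0}^{-1},\ B_{j,0}^{-1},\ A_{j,1},\ \ldots,\ B_{j,5}^{-1},$$
and \eqref{cancel} is \eqref{six}. For $u=f_jq_l^{-1}$ they are
$$A_{j,0}^{\nu_l},\ A_{j,0}^{-\nu_l},\ \ldots,\ A_{j,5}^{\nu_l},\ A_{j,5}^{-\nu_l},$$
which cancel in pairs. The case $u=f_j'q_l^{-1}$ is the same, with $B$ in place of $A$.

Finally, put $K_{u,i}:=C_{u,0}\cdots C_{u,i-1}$ for $0\le i\le12s$. Then $K_{u,0}=1$, and $K_{u,12s}=1$ by \eqref{cancel}. Let
$$K:=\prod_{u\in\mathcal U}\ \prod_{i=1}^{12s-1}K_{u,i}[uw^i].$$
By \eqref{sigma}, we have $\sigma A[uw^i]\sigma^{-1}=A[uw^{i-1}]$ for $1\le i<12s$. Hence
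$$K(C\sigma)K^{-1}=H[1]\left(\prod_{u\in\mathcal U}\ \prod_{i=0}^{12s-1}\big(K_{u,i}C_{u,i}K_{u,i+1}^{-1}\big)[uw^i]\right)\sigma=H[1]\,\sigma.$$
Thus $H[1]\sigma$ is conjugate to a value of $w$. This proves Theorem C, and with it Theorem A. \qed

\begin{thebibliography}{AGKS}

\bibitem[AGKS]{AGKS} N. Avni, T. Gelander, M. Kassabov and A. Shalev, \emph{Word values in $p$-adic and adelic groups}, Bull. Lond. Math. Soc. 45 (2013), 1323--1330.

\bibitem[AM]{AM} N. Avni and C. Meiri, \emph{Words have bounded width in $\SL(n,\Z)$}, Compos. Math. 155 (2019), 1245--1258.

\bibitem[Bo]{Bo} A. Borel, \emph{On free subgroups of semisimple groups}, Enseign. Math. 29 (1983), 151--164.

\bibitem[Br]{Br} P. Brunovsk\'y, \emph{A classification of linear controllable systems}, Kybernetika 6 (1970), 173--188.

\bibitem[DM]{DM} R. Dougherty and J. Mycielski, \emph{Representations of infinite permutations by words (II)}, Proc. Amer. Math. Soc. 127 (1999), 2233--2243.

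\bibitem[DV]{DV} R. K. Dennis and L. N. Vaserstein, \emph{On a question of M. Newman on the number of commutators}, J. Algebra 118 (1988), 150--161.

\bibitem[Ek]{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991), 53--59.

\bibitem[Ha]{Ha} M. Hall, \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. 67 (1949), 421--432.

\bibitem[LM]{LM} A. Lubotzky and C. Meiri, \emph{Sieve methods in group theory I: Powers in linear groups}, J. Amer. Math. Soc. 25 (2012), 1119--1148.

\bibitem[LOST]{LOST} M. W. Liebeck, E. A. O'Brien, A. Shalev and P. H. Tiep, \emph{The Ore conjecture}, J. Eur. Math. Soc. 12 (2010), 939--1008.

\bibitem[LST]{LST} M. Larsen, A. Shalev and P. H. Tiep, \emph{The Waring problem for finite simple groups}, Ann. of Math. 174 (2011), 1885--1950.

\bibitem[LW]{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954), 819--827.

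\bibitem[Ly]{Ly} R. C. Lyndon, \emph{Words and infinite permutations}, in: Mots, Herm\`es, Paris, 1990, 143--152.

\bibitem[MKS]{MKS} W. Magnus, A. Karrass and D. Solitar, \emph{Combinatorial Group Theory}, Interscience, New York, 1966.

\bibitem[Po]{Po} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. 118 (2003), 353--373.

\bibitem[SGV]{SGV} A. Salehi Golsefidy and P. P. Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. 22 (2012), 1832--1891.

\bibitem[ST]{ST} J. Schneider and A. Thom, \emph{Word images in symmetric and classical groups of Lie type are dense}, Pacific J. Math. 311 (2021), 475--504.

\end{thebibliography}

\end{document}
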